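\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\ab}{{\textup{ab}}}
\newcommand{\tors}{{\textup{tors}}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\Kbar}{{\bar K}}
\newcommand{\Kur}{{\breve K}}
\newcommand{\bfx}{{\mathbf x}}
\newcommand{\Gal}{\operatorname{Gal}}
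\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\SP}{\operatorname{Sp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[A Lehmer Inequality over Abelian Extensions]
{A Lehmer Inequality over Abelian Extensions for Abelian Varieties
with a Place of Toric Rank One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A/K$ be a geometrically simple abelian variety of dimension
$g\ge2$ over a number field, and suppose that $A$ has a place $v$ of
toric rank one. We prove that
$\hhat(P)\ge C\,[K^\ab(P):K^\ab]^{-4/g}$ for every nontorsion point
$P\in A(\Kbar)$. For $g\ge4$ this gives Lehmer's inequality relative
to $K^\ab$, with no logarithmic loss. The bound remains true when
$K^\ab$ is replaced by the largest Galois extension of $K$ in which
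inertia at $v$ is central.
\end{abstract}

\maketitle

\section{Introduction}

Lehmer's problem~\cite{Lehmer}, transported to an abelian variety $A$
over a number field $K$, asks whether $\hhat(P)\ge C/[K(P):K]$ for all
nontorsion points $P$. Baker~\cite{Baker} and
Silverman~\cite{Silverman} found that on an elliptic curve the height
does not decay at all in abelian extensions of $K$, and together they
proved the same for all abelian varieties~\cite{BakerSilverman}. One
therefore expects only the degree over $K^\ab$ to matter:
\begin{equation}
  \label{eq:relative}
  \hhat(P)\ge \frac{C}{[K^\ab(P):K^\ab]}.
\end{equation}
The published results close to~\eqref{eq:relative} assume complex
multiplication, which is used to lift Frobenius to characteristic
zero. We prove~\eqref{eq:relative}, and more, for a large class of
abelian varieties with endomorphism ring $\ZZ$.

We say that $A$ has \emph{toric rank one} at a finite place $v$ if,
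over an extension where $A$ becomes semistable, the torus in its
reduction above $v$ has dimension one. The Jacobian of a curve that
reduces to an irreducible curve with a single node is the basic
example.

\begin{theorem}
\label{thm:main}
Let $A/K$ be a geometrically simple abelian variety of dimension
$g\ge2$ that has toric rank one at some place $v$, and let $\hhat$ be
the canonical height attached to a symmetric ample line bundle
$\Lcal$. There is a constant $C=C(A/K,\Lcal)>0$ such that
$$
  \hhat(P)\ge C\,[K^\ab(P):K^\ab]^{-4/g}
$$
for all nontorsion $P\in A(\Kbar)$. In particular,
\eqref{eq:relative} holds if $g\ge4$.
\end{theorem}

\begin{remark}
We prove the theorem with $K^\ab$ replaced by a field $\Omega$ that
contains both $K^\ab$ and every extension of $K$ unramified above $v$.
The hypotheses hold for almost all hyperelliptic Jacobians. For
instance, \eqref{eq:relative} holds for the Jacobian of $y^2=x^n-x-1$
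for every $n\ge9$.
\end{remark}

\begin{remark}
Division points show that the exponent cannot be smaller than $1/g$,
and $1/g$ is the value predicted by David and
Hindry~\cite{DavidHindry}. We fall short of it by a factor of four. We
also prove nothing new for elliptic curves.
\end{remark}

Section~\ref{sec:history} reviews earlier work and the sources of our
methods. Section~\ref{sec:prelim} bounds the divisibility of a
determinant formed from points of small height. In
Section~\ref{sec:torsion} we study torsion over $\Omega$, in order to
reduce to points no two of whose conjugates differ by torsion. In
Section~\ref{sec:position} we show that a hypersurface contains few
small points, which guarantees that our determinants are not zero. The
next two sections make these determinants small at $v$. If $P$ is only
mildly ramified, then suitable multiples of $P$ are unevenly spread
over the components of the reduction (Section~\ref{sec:mild}). If $P$
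is highly ramified, then multiplication by a power of the residue
characteristic produces many congruences among its conjugates
(Section~\ref{sec:high}). The cases are combined in
Section~\ref{sec:proof}, and Section~\ref{sec:complements} contains
consequences and examples.

\section{Earlier Results}
\label{sec:history}

\subsection{Bounds in Terms of the Degree}
For algebraic numbers the best general estimate is
Dobrowolski's~\cite{Dobrowolski}. Table~\ref{table:absolute} lists
bounds for simple abelian varieties, with $D=[K(P):K]$. The recent
theorem of Mello covers all elliptic curves over $\QQ$, and their
products. For the varieties in Theorem~\ref{thm:main}, the best bound
that we have found in the literature is Masser's, with exponent
$2g+1$.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}\hline
$\hhat(P)\gg{}$ & Hypothesis & Reference\\ \hline\hline
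$D^{-1}(\log 2D)^{-3}$ & $g=1$, CM & Laurent \cite{Laurent}\\ \hline
$D^{-2g-1}(\log 2D)^{-2g}$ & none & Masser, see \cite{GaudronRemond}\\ \hline
$D^{-2}(\log 2D)^{-2}$ & $g=1$, $j$ nonintegral
  & Hindry--Silverman \cite{HindrySilverman}\\ \hline
$D^{-1/g}(\log 2D)^{-\kappa}$ & CM & David--Hindry \cite{DavidHindry}\\ \hline
$D^{-1-\e}$ & $g=1$, a supersingular prime & Mello \cite{Mello}\\ \hline
\end{tabular}
\medskip
\caption{Lower bounds with $D=[K(P):K]$}
\label{table:absolute}
\end{table}

\subsection{Bounds over Abelian Extensions}
Amoroso and Dvornicich~\cite{AmorosoDvornicich} proved that the Weil
height has a gap on $\QQ^\ab$, and Amoroso and
Zannier~\cite{AmorosoZannier} proved a Dobrowolski bound relative to
$K^\ab$. Table~\ref{table:relative} lists the analogues for simple
abelian varieties. Gaps have also been found over the torsion field of
an elliptic curve defined over $\QQ$, by Habegger~\cite{Habegger}, and
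for dynamical heights over $K^\ab$, by Ferraguti and
Pagano~\cite{FerragutiPagano}.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}\hline
$\hhat(P)\gg{}$ & Hypothesis & Reference\\ \hline\hline
$1$ & $D=1$, $g=1$ & Baker \cite{Baker}, Silverman \cite{Silverman}\\ \hline
$1$ & $D=1$ & Baker--Silverman \cite{BakerSilverman}\\ \hline
$D^{-1}(\log 2D)^{-\kappa}$ & $g=1$, CM & Ratazzi \cite{Ratazzi}\\ \hline
$D^{-1/g}(\log 2D)^{-\kappa}$ & CM & Carrizosa \cite{Carrizosa}\\ \hline
$D^{-4/g}$ & $g\ge2$, toric rank one & Theorem \ref{thm:main}\\ \hline
\end{tabular}
\medskip
\caption{Lower bounds with $D=[K^\ab(P):K^\ab]$}
\label{table:relative}
\end{table}

\subsection{Sources of the Method}
Fourier analysis at a place of bad reduction was applied to Lehmer's
problem in~\cite{HindrySilverman}, and Section~\ref{sec:mild} is a
quantitative form of Gubler's tropical
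equidistribution~\cite{Gubler}. The congruence that we use in ramified
abelian extensions descends
from~\cite{AmorosoDvornicich,AmorosoZannier}. The sections in the
proof of Proposition~\ref{prop:determinant} are modeled on those of
Baker~\cite{BakerGreen} and Looper~\cite{Looper}, and
Lemma~\ref{lem:powers} is an elementary relative of Lech's
inequality~\cite{Lech}. In Section~\ref{sec:position}, the use of
Hilbert functions, the treatment of translates, and the descent on
dimension follow the work of Amoroso and Viada on
tori~\cite{AmorosoViada1,AmorosoViada2}. Galateau~\cite{Galateau}
proved related bounds on abelian varieties under a hypothesis on the
density of ordinary primes, which we do not need.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}
Fix $A/K$, $\Lcal$ and $v$ as in Theorem~\ref{thm:main}. We use the
following notation.
\begin{itemize}
\item $\Gamma=\Gal(\Kbar/K)$, with Haar probability measure $d\s$.
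\item $\CC_u$ is the completed algebraic closure of $K_u$, for a place
$u$ of $K$. We fix an embedding $\Kbar\subset\CC_u$.
\item $p$, $q$ and $\pi$ are the residue characteristic, the order of
the residue field, and a uniformizer of $K_v$.
\item $I_v\subset\Gamma$ is the inertia group at $v$. It is the
absolute Galois group of $\Kur$, the completion of the maximal
unramified extension of $K_v$.
\item $\Omega$ is the largest Galois extension of $K$ such that the
image of $I_v$ in $\Gal(\Omega/K)$ is central.
\end{itemize}
Implied constants depend only on $A/K$, $\Lcal$ and $v$, and on $\e$
where it appears.

Our goal is a lower bound for $\hhat(P)$ by a negative power of
$[\Omega(P):\Omega]$. A finite extension of $K$ enlarges $\Omega$, and
an isogeny or a change of $\Lcal$ alters heights by a bounded factor.
So we may assume that $A$ has a principal polarization, that it has
split semistable reduction at $v$, and that $\Lcal$ is the fourth
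power of a symmetric ample bundle. Then $\Lcal$ gives a projectively
normal embedding $A\subset\PP^r$, and every bundle algebraically
equivalent to $\Lcal$ is free of base points. We put
$$
  V_n=H^0(A,\Lcal^n),\qquad\text{so that}\qquad \dim V_n=(r+1)n^g,
$$
and we call the elements of $V_n\otimes\Kbar$ \emph{sections of degree
$n$}.

We rigidify $\Lcal$ and give it its canonical metrics, for which
$[2]^*\Lcal\cong\Lcal^4$ is an isometry. If $F/K$ is finite,
$x\in A(F)$, and $s$ is a nonzero vector in the fiber of $\Lcal^n$ at
$x$, then
\begin{equation}
  \label{eq:height}
  n\hhat(x)=-\sum_{w}\frac{[F_w:\QQ_w]}{[F:\QQ]}\log\|s\|_w,
\end{equation}
where $w$ runs over the places of $F$.

\subsection{Determinants}
Let $u$ be a finite place of $K$, and let $\bfx=(x_1,\dots,x_N)$ be
points of $A(\CC_u)$. Define
$$
  \delta_{u,n}(\bfx)=-\log\,\sup\bigl\|\det\bigl(s_i(x_j)\bigr)\bigr\|_u\ge0,
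$$
where $s_1,\dots,s_N$ run over the unit ball of $V_n\otimes\CC_u$ for
the sup norm.

\begin{proposition}
\label{prop:determinant}
Let $n\ge2$. Suppose that $x_1,\dots,x_N\in A(\Kbar)$ have height at
most $h$ and impose independent conditions on sections of degree $n$.
Then, uniformly in the finite place $u$,
$$
  \int_\Gamma\delta_{u,n}(\s\bfx)\,d\s\ll N(nh+\log n).
$$
\end{proposition}

\begin{proof}
The sections in $[2]^*V_1\subset V_4$ have no common zero, so
$\bigoplus V_n$ is a finite module over the algebra that they
generate. Fix homogeneous module generators $f_j$. Then
$$
  V_n=\sum_j f_j\cdot[2]^*V_{(n-\deg f_j)/4},
$$
where we keep the terms whose index is a nonnegative integer. For a
place $w$ of $K$, let $C_w$ be the maximum of $1$ and the sup norms of
the $f_j$. Almost all $C_w$ equal $1$. Since $[2]^*$ preserves sup
norms, induction shows that $V_n$ is spanned by sections whose sup norm
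at every $w$ is at most $C_w^{1+\log_4n}$.

Choose $N$ of these sections with $\det(s_i(x_j))\ne0$, and
apply~\eqref{eq:height} to this determinant over a Galois extension
containing the $x_j$. The weighted sum of its logarithmic norms is
$-n\sum\hhat(x_j)\ge-Nnh$. Estimating at each place, the same sum is at
most
$$
  O(N\log n)+\log N!
  -\frac{[K_u:\QQ_u]}{[K:\QQ]}\int_\Gamma\delta_{u,n}(\s\bfx)\,d\s.
$$
Since $N\le\dim V_n$, we have $\log N!\ll N\log n$, and the result
follows.
\end{proof}

\subsection{Congruences}
Let $\Ocal$ be the valuation ring of $\CC_u$, and let $a\ne0$ lie in
its maximal ideal. A finitely generated submodule of $\Ocal^\rho$ is
free of rank at most $\rho$. Hence a finitely generated submodule of a
module with $\rho$ generators again has $\rho$ generators.

Let $X$ be a finite family of points of $A(\CC_u)$. Choose a vector of
norm one in each fiber of $\Lcal$ over $X$. Evaluation then maps the
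unit ball of $V_n\otimes\CC_u$ to $\Ocal^X$. We say that \emph{$V_n$
has rank at most $\rho$ modulo $a$ on $X$} if the image in
$(\Ocal/a)^X$ lies in a submodule with at most $\rho$ generators.

\begin{lemma}
\label{lem:rank}
If $V_n$ has rank at most $\rho$ modulo $a$ on $N'$ of the points
$x_1,\dots,x_N$, then
$\delta_{u,n}(\bfx)\ge(N'-\rho)\log|a|_u^{-1}$.
\end{lemma}

\begin{proof}
Expand the determinant along the corresponding $N'$ columns. Each minor
is of the form $\det(U+aU')$, with $U$ and $U'$ integral and $U$ of
rank at most $\rho$. Now use multilinearity.
\end{proof}

The next lemma raises the modulus of a congruence at polynomial cost.
Let $X$ be a finite family in $\PP^s(\CC_u)$, written in coordinates of
maximum norm one. Let $\rho(X,n,a)$ be the least number of generators
of the image in $(\Ocal/a)^X$ of the forms of degree $n$ over $\Ocal$.
If $X$ is a family in $\Ocal^s$, we define $\rho(X,a)$ in the same way,
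using polynomials of all degrees.

\begin{lemma}
\label{lem:powers}
For every integer $T\ge1$,
\begin{align*}
  \rho\bigl(X,(s+1)Tn,a^T\bigr)&\le(s+1)^{s+1}T^s\rho(X,n,a),\\
  \rho(X,a^T)&\le(s+1)^{s+1}T^s\rho(X,a)
\end{align*}
in the projective and affine cases respectively.
\end{lemma}

\begin{proof}
Take the forms of degree $n$ that vanish on $X$ modulo $a$, and let $U$
be their reduction modulo the maximal ideal. By Nakayama's lemma,
$\rho(X,n,a)$ is the codimension of $U$. For a fixed monomial order, it
is thus the number of exponents of degree $n$ that are not leading
exponents of elements of $U$.

Let $\beta=(\beta_0,\dots,\beta_s)$ have degree $(s+1)Tn$. Choose $i$
with $\beta_i\ge Tn$, and put
$$
  \alpha_j=\Bigl\lfloor\frac{\beta_j}{(s+1)T}\Bigr\rfloor\quad(j\ne i),
  \qquad \alpha_i=n-\sum_{j\ne i}\alpha_j.
$$
Then $0\le T\alpha\le\beta$ in each coordinate, and each $\alpha$
arises from at most $(s+1)^{s+1}T^s$ exponents $\beta$. Suppose that
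$f$ vanishes on $X$ modulo $a$ and that its reduction has leading
exponent $\alpha$. The product of $f^T$ and the monomial with exponent
$\beta-T\alpha$ vanishes on $X$ modulo $a^T$, and its reduction has
leading exponent $\beta$. This proves the first inequality.

In the affine case the coordinate functions on $X$ are integral over
$\Ocal$. So polynomials of some bounded degree already give the whole
image, and we take $n$ large in the first inequality.
\end{proof}

\section{Torsion Points over $\Omega$}
\label{sec:torsion}

The geometric endomorphism algebra of $A$ is a division algebra, and it
acts on the one-dimensional rational character space of the torus at
$v$. It is therefore $\QQ$. In this situation Hall~\cite[Theorem~1]{Hall}
proves that $\Gamma$ maps onto $\GSp_{2g}(\FF_\ell)$ for all large
$\ell$. It follows that the Mumford--Tate conjecture holds for $A$ at
every $\ell$~\cite[Theorem~4.3]{LarsenPink}, and that the image of
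$\Gamma$ in $\GSp_{2g}(\hat\ZZ)$ is open
(see~\cite{CadoretMoonen,Serre}).

\begin{proposition}
\label{prop:torsion}
If $\xi\in A(\Kbar)$ has order $k$, then
$[\Omega(\xi):\Omega]\gg k^{2g}$.
\end{proposition}

\begin{proof}
Let $G_\ell$ and $H_\ell$ be the intersections of the images of
$\Gamma$ and $\Gal(\Kbar/\Omega)$ with the subgroup
$\SP_{2g}(\ZZ_\ell)$ of $\GSp_{2g}(\hat\ZZ)$. Each $G_\ell$ is open in
$\SP_{2g}(\ZZ_\ell)$, with equality for large $\ell$. The closed normal
subgroup $H_\ell$ of $G_\ell$ contains all commutators $[x,\tau]$ with
$x\in G_\ell$ and $\tau\in I_v$.

For every $\ell$, some $\tau\in I_v$ acts on the $\ell$-adic Tate module
as a nonscalar. For $\ell\ne p$ we may take a transvection. For
$\ell=p$, inertia acts by the cyclotomic character on the toric line
and trivially on a quotient of rank one. Such a $\tau$ centralizes no
open subgroup of $G_\ell$, so $H_\ell$ is infinite. Since
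$\mathfrak{sp}_{2g}$ is simple, $H_\ell$ is open.

For large $\ell$ we can choose $\tau$ to be a nontrivial transvection
modulo $\ell$. The reduction of $H_\ell$ is then a noncentral normal
subgroup of $\SP_{2g}(\FF_\ell)$, hence the whole group, and so
$H_\ell=\SP_{2g}(\ZZ_\ell)$ by Serre's lifting lemma~\cite{Serre}. Thus
$\prod H_\ell$ has finite index in $\SP_{2g}(\hat\ZZ)$. The latter
group is transitive on the points of order $k$, and there are at least
$k^{2g}/\zeta(2g)$ of them.
\end{proof}

Call a nontorsion point \emph{reduced} if no two of its
$\Gamma$-conjugates differ by a nonzero torsion point. Multiplication
by any nonzero integer is then injective on its conjugates.

\begin{lemma}
\label{lem:reduced}
Let $P\in A(\Kbar)$ be nontorsion, let $D=[\Omega(P):\Omega]$, and let
$\e>0$. There are a reduced point $P_0$, a divisor $b$ of $D$, and a
torsion point $\xi$, of order $k_1$ say, such that
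$$
  [\Omega(P_0):\Omega]=D/b,\qquad
  [\Omega(P_0,\xi):\Omega]\le Db,\qquad
  \hhat(P_0)\ll k_1^{2+\e}\,\hhat(P).
$$
\end{lemma}

\begin{proof}
Let $\Delta\subset\Gamma$ be the group of $\s$ for which
$\xi_\s=\s P-P$ is torsion, and let $k$ be the order of the class of
the cocycle $(\xi_\s)$ in $H^1(\Delta,A_\tors)$. Some torsion translate
$P_0$ of $kP$ is fixed by $\Delta$. This point is reduced, its
stabilizer is $\Delta$, and $\hhat(P_0)=k^2\hhat(P)$.

Put $b=[\Omega(P):\Omega(P_0)]$. For $\s\in\Delta$, the field
$\Omega(\s P)$ also has degree $b$ over $\Omega(P_0)$. So
$\Omega(P_0,\xi_\s)$ has degree at most $(D/b)b^2=Db$ over $\Omega$. It
remains to choose $\s$ so that the order $k_\s$ of $\xi_\s$ is nearly
as large as $k$.

Let $\ell^j$ be a prime power dividing $k$. The $\s$ with
$\ord_\ell(k_\s)\le\ord_\ell(k)-j$ form an open subgroup $\Delta'$ of
$\Delta$. By corestriction, $[\Delta:\Delta']\,\ell^{\ord_\ell(k)-j}$
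kills the $\ell$-part of our cohomology class. Hence $\ell^j$ divides
$[\Delta:\Delta']$. It follows that the mean of
$\log\bigl(k/\gcd(k,k_\s)\bigr)$ over $\Delta$ is at most
$$
  \sum_{\ell\mid k}\frac{\log\ell}{\ell-1},
$$
which is $o(\log k)$ as $k\to\infty$. So $k^2\ll k_\s^{2+\e}$ for some
$\s$, and we take $\xi=\xi_\s$.
\end{proof}

\section{Small Points on Hypersurfaces}
\label{sec:position}

This section uses the simplicity of $A$, but not the place $v$. All
subvarieties are taken over $\Kbar$.

\begin{theorem}
\label{thm:position}
There are positive integers $\kappa$ and $n_0$ with the following
property. Let $n\ge n_0$, and let $X\subset A(\Kbar)$ be a finite set
of points of height at most $n^{-1}(\log n)^{-\kappa}$. If a nonzero
section of degree $n$ vanishes on $X$, then
$\#X\le n^g(\log n)^\kappa$.
\end{theorem}

We recall two bounds for the Hilbert function $H(W,\nu)$ of an
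irreducible variety $W\subset\PP^r$ of dimension $d$.
Chardin~\cite{Chardin} proves that
\begin{equation}
  \label{eq:upper}
  H(W,\nu)\ll\nu^d\deg W\qquad(\nu\ge1).
\end{equation}
If $W$ is an irreducible component of the common zero set of forms of
degree at most $n$, then Chardin and
Philippon~\cite[Corollaire~3]{ChardinPhilippon} prove that
\begin{equation}
  \label{eq:lower}
  H(W,\nu)\gg\nu^d\deg W\qquad(\nu\ge2rn).
\end{equation}
Both constants depend only on $r$. See also~\cite{AmorosoViada2}.

We say that a closed subset of $A$ is \emph{cut out in degree $n$} if
it is the common zero set of sections of degree $n$. By B\'ezout's
theorem, the degrees of its components then add up to at most
$n^g\deg A$. The common zero set of sections of bundles algebraically
equivalent to $\Lcal^n$ is cut out in degree $n+1$. To see this,
multiply each section by all sections of the complementary bundle,
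which has no base points.

\begin{lemma}
\label{lem:onestep}
There is a constant $\kappa_1$ such that the following holds for all
large $n$, with $n'=\lfloor n(\log n)^{\kappa_1}\rfloor$. Let $W$ be a
component of a set cut out in degree $n$, with $0<\dim W<g$. Then some
section of degree $n'$ vanishes at all points of $W$ of height at most
$1/n'$, but does not vanish on $W$.
\end{lemma}

\begin{proof}
Let $d=\dim W$. The stabilizer $\bigcap_{x\in W}(W-x)$ of $W$ is finite,
because $A$ is simple. It is cut out in degree $\deg W+1\ll n^g$, so its
order is $O(n^{g^2})$ and has $O(\log n)$ prime factors. Put
$T=\lceil(\log n)^2\rceil$. By the Chebotarev theorem there is a prime
$\ell$ that splits completely in $K$, does not divide this order, and
satisfies
$$
  T^{r+1}\le\ell\le2T^{r+1}.
$$
The map $[\ell]$ is birational from $W$ to $W'=[\ell]W$, so
$\deg W'=\ell^{2d}\deg W$.

\smallskip
\emph{Step 1: $W'$ is a component of a set cut out in degree
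$\ell^{2g}n$.}
Let $\Sigma$ be the given set with component $W$, and put
$$
  S=\{t\in A[\ell]:W+t\subset\Sigma\},\qquad
  \Sigma'=\bigcap_{t\in S}(\Sigma-t).
$$
Then $\Sigma'$ is cut out in degree $n+1$, and $W$ is a component of
it. If $t\in A[\ell]$ and $W+t\subset\Sigma'$, then $S+t\subset S$. So
$S+t=S$, the set $\Sigma'$ is stable under $t$, and $W+t$ is again a
component of $\Sigma'$. Therefore $W'$ is a component of
$[\ell]\Sigma'$.

Now $[\ell]\Sigma'$ is the common zero set of the norms under $[\ell]$
of the sections of degree $n+1$ vanishing on $\Sigma'$. These norms are
sections of a bundle algebraically equivalent to
$\Lcal^{\ell^{2g-2}(n+1)}$. This completes the step.

\smallskip
Put $\nu_0=2r\ell^{2g}n$ and $\nu=(r+1)T\nu_0$, and take $\kappa_1$ so
large that $n'\ge\ell^2\nu$. Suppose that the lemma fails. Then there
is a finite set $X\subset W$ of points of height at most $1/n'$ such
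that every section of degree $n'$ vanishing on $X$ vanishes on $W$. The
same follows in all lower degrees. Pulling back by $[\ell]$, we see
that $[\ell]X$ contains
\begin{equation}
  \label{eq:manyconditions}
  N=H(W',\nu)\gg\nu_0^d\,\ell^{2d}\deg W
\end{equation}
points $x_1,\dots,x_N$ that impose independent conditions in degree
$\nu$. Here we used~\eqref{eq:lower}.

Let $u$ be a place above $\ell$, and let $\Ocal\subset\CC_u$ be the
valuation ring. Since $\ell$ is large, $A\subset\PP^r$ has good and
projectively normal reduction $\tilde A/\FF_\ell$ at $u$, and the unit
ball of $V_\nu\otimes\CC_u$ is the image of the forms of degree $\nu$
over $\Ocal$.

\smallskip
\emph{Step 2: $\rho([\ell]\s X,\nu_0,\ell)\le H(W,\ell\nu_0)$ for all
$\s\in\Gamma$.}
On $\tilde A$, write $[\ell]=\Phi\Psi=\Psi\Phi$, where $\Phi$ is the
Frobenius endomorphism. The bundle $\Psi^*\Lcal\otimes\Lcal^{-\ell}$ is
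killed by $\Phi^*$, which is the $\ell$th power map. So it lies in
$\Pic^0$. Being symmetric, it is also killed by $2$, and hence it is
trivial. Thus $\Psi$ is given by forms $\psi_0,\dots,\psi_r$ of degree
$\ell$, which we lift to $\ZZ$. For $x\in A(\CC_u)$ we get
$$
  [\ell]x\equiv\bigl(\psi_0(x)^\ell:\dots:\psi_r(x)^\ell\bigr)
  \pmod{\ell\Ocal}.
$$
In these coordinates, the vector of values of a monomial of degree
$\nu_0$ on $[\ell]\s X$ is congruent to the entrywise $\ell$th power of
the vector of values of a form of degree $\ell\nu_0$ on $\s X$. The
latter vectors lie in a free submodule of $\Ocal^X$ of rank at most
$H(W,\ell\nu_0)$. The $\ell$th power map is additive modulo $\ell$, so
the $\ell$th powers of a basis span all the vectors in question.

\smallskip
By Step~2, Lemma~\ref{lem:powers}, \eqref{eq:upper}
and~\eqref{eq:manyconditions},
$$
  \rho([\ell]\s X,\nu,\ell^T)\ll T^r(\ell\nu_0)^d\deg W\ll N/T.
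$$
So Lemma~\ref{lem:rank} gives
$\delta_{u,\nu}(\s\bfx)\ge\frac12NT\log\ell$ for every $\s$. On the
other hand, the $x_j$ have height at most $\ell^2/n'\le1/\nu$, so
Proposition~\ref{prop:determinant} bounds the mean of
$\delta_{u,\nu}(\s\bfx)$ by $O(N\log n)$. This contradicts the choice
of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:position}]
Let $\Sigma\ne A$ be the zero set of the given section. Put $m_0=n$ and
$m_{i+1}=m_i'$, in the notation of Lemma~\ref{lem:onestep}. If $\kappa$
is large, the points of $X$ have height at most $1/m_g$. We claim that
for every irreducible $Y\subset\Sigma$ of positive dimension, some
section of degree $m_g$ vanishes on $X\cap Y$ but not on $Y$.

Suppose not. Let $\Sigma_i$ be the common zero set of the sections of
degree $m_i$ that vanish on $Y$, so that
$\Sigma\supset\Sigma_0\supset\dots\supset\Sigma_g\supset Y$. Let $i<g$,
and let $W$ be a component of $\Sigma_i$ containing $Y$. The section
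given by Lemma~\ref{lem:onestep} vanishes on $X\cap Y$, and hence on
$Y$, but not on $W$. So $W\not\subset\Sigma_{i+1}$. The largest
dimension of a component of $\Sigma_i$ containing $Y$ therefore drops
at each of $g$ steps, which is impossible.

The claim, B\'ezout's theorem and induction on dimension give
$\#(X\cap Y)\le m_g^{\dim Y}\deg Y$. Summing over the components of
$\Sigma$, we find that $\#X\le n\,m_g^{g-1}\deg A$. This is at most
$n^g(\log n)^\kappa$ if $\kappa$ is large.
\end{proof}

\section{The Mildly Ramified Case}
\label{sec:mild}

In this section and the next, $\Ocal$ is the valuation ring of $\CC_v$
and $\ord$ is the valuation with $\ord\pi=1$.

\subsection{Uniformization}
We use Raynaud's uniformization and the accompanying theory of theta
functions in the following form. See~\cite{BoschLutkebohmert}
and~\cite{FRSS}, and see~\cite[\S4]{Gubler} for the metric.

\begin{enumerate}
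\item[(U1)]
There is an extension $1\to\GG_m\to G\to B\to0$ over the integers of
$K_v$, with $B$ an abelian scheme of dimension $g-1$, and there is a
point $\gamma\in G(K_v)$, such that
$A(\CC_v)=G(\CC_v)/\gamma^\ZZ$ compatibly with the Galois action. Let
$\val\colon G(\CC_v)\to\QQ$ be the homomorphism that vanishes on
$G(\Ocal)$ and equals $\ord$ on $\GG_m$. Then $\vartheta=\val\gamma$ is
a positive integer. We write $y(x)=\val(x)/\vartheta$.

\item[(U2)]
The pullback of $\Lcal$ to $G$ is the pullback of an ample bundle
$\Mcal$ on $B_\Ocal$. Its canonical metric is the metric defined by
$\Mcal$, multiplied by $|\pi|^{\frac12d\vartheta y^2+\beta y}$, for some
integer $d\ge1$ and some $\beta\in\QQ$.

\item[(U3)]
A section $f\in V_n\otimes\CC_v$ pulls back to a convergent series
$\sum_{k\in\ZZ}f_k$, with $f_k$ of weight $k$ under $\GG_m$. Thus $f_k$
is a section of $\Mcal^n\otimes\Ecal^k$ on $B_{\CC_v}$, where
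$\Ecal\in\Pic^0(B)$ is determined by $G$. The terms
$f_0,\dots,f_{nd-1}$ may be prescribed arbitrarily, and the $f_{k+jnd}$
for $j\in\ZZ$ are the translates of $f_k$ by the powers of $\gamma$.
\end{enumerate}

The function $y$ induces an $I_v$-invariant homomorphism
$$
  \trop\colon A(\CC_v)\longrightarrow\QQ/\ZZ.
$$
Each $x\in A(\Kbar)$ has a unique lift $\tilde x\in G(\CC_v)$ with
$0\le y(\tilde x)<1$, and $x\mapsto\tilde x$ commutes with $I_v$. Let
$e(x)$ be the size of the $I_v$-orbit of $x$. Then $\tilde x$ is
defined over an extension of $\Kur$ of degree $e(x)$, so
\begin{equation}
  \label{eq:order}
  \text{the order of $\trop(x)$ divides $\vartheta e(x)$.}
\end{equation}

Write $\|f\|$ and $\|f_k\|$ for sup norms on $G(\CC_v)$. The Cauchy
estimates on the orbits of $\Ocal^*$ give $\|f\|=\max_k\|f_k\|$.
Completing the square in (U2) gives
\begin{equation}
  \label{eq:gaussian}
  \sup_{y(x)=y}\|f_k(x)\|=\|f_k\|\cdot|\pi|^{c_0n(y-y_k)^2},
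\end{equation}
where $c_0=d\vartheta/2$ and $y_k=-k/(nd)-\beta/(d\vartheta)$.

\subsection{Uneven Distribution}
By~\eqref{eq:gaussian}, each term of a theta function is concentrated
near one point of $\RR/\ZZ$, and these points are equally spaced. A
determinant is therefore small unless the points $\trop(x_j)$ are
evenly spread.

\begin{proposition}
\label{prop:bias}
Let $n\ge2$ and $N=\dim V_n$. For all $x_1,\dots,x_N\in A(\CC_v)$,
$$
  \delta_{v,n}(\bfx)\gg\frac nN
  \biggl|\sum_{j=1}^N\chi(\trop x_j)\biggr|^2,
$$
where $\chi$ is the standard character of $\RR/\ZZ$.
\end{proposition}

\begin{proof}
By (U3), $V_n\otimes\CC_v$ is the orthogonal sum of $nd$ subspaces of
equal dimension, one for each class of $k$ modulo $nd$. On each of them
the sup norm is a multiple, by an element of $|\CC_v^*|$, of the norm
defined by the lattice $H^0(B_\Ocal,\Mcal^n\otimes\Ecal^k)$. So there
is an orthonormal basis adapted to this decomposition, and it computes
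$\delta_{v,n}$.

By~\eqref{eq:gaussian}, each term in the expansion of the determinant
has valuation at least $c_0n\sum_j\eta_j^2$. Here $\eta_j$ is the
distance in $\RR/\ZZ$ from $\trop x_j$ to a point $y_{k(j)}$, and
$k(j)$ takes each value modulo $nd$ equally often. Since
$\sum_j\chi(y_{k(j)})=0$, we have
$|\sum_j\chi(\trop x_j)|\ll\sum_j\eta_j$. The Cauchy--Schwarz
inequality finishes the proof.
\end{proof}

If $P$ is only mildly ramified, then by~\eqref{eq:order} the points
$\trop(\s P)$ are confined to a small set. The next lemma shows that
many multiples of $P$ are then unevenly distributed. For a measure
$\mu$ on $\RR/\ZZ$, put $\hat\mu(a)=\int\chi(ay)\,d\mu(y)$.

\begin{lemma}
\label{lem:fejer}
Let $\mu$ be a probability measure on $\RR/\ZZ$ that gives mass at
least $1/2$ to a set with at most $Q$ elements, and let $L\ge16Q$ be an
integer. There is a complex number $\omega$ with $|\omega|=1$ such that
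$$
  \operatorname{Re}\bigl(\omega\hat\mu(a)\bigr)\ge\frac1{6\sqrt Q}
$$
for at least $L/(128Q)$ integers $a$ with $1\le a<L$.
\end{lemma}

\begin{proof}
The Fej\'er kernel of order $L$ is nonnegative and equals $L$ at $0$,
so
$$
  \sum_{|a|<L}\Bigl(1-\frac{|a|}L\Bigr)|\hat\mu(a)|^2
  \ge L\sum_y\mu(\{y\})^2\ge\frac L{4Q}.
$$
Thus $\sum_{1\le a<L}|\hat\mu(a)|^2\ge L/(8Q)-1/2$. The terms smaller
than $1/(16Q)$ contribute at most $L/(16Q)$, and no term exceeds $1$.
So $|\hat\mu(a)|\ge1/(4\sqrt Q)$ for at least $L/(32Q)$ values of $a$.
At least a quarter of these numbers $\hat\mu(a)$ lie in one quadrant.
\end{proof}

\section{The Highly Ramified Case}
\label{sec:high}

\subsection{A Congruence in Abelian Extensions}
The decomposition group at $v$ in $\Gal(\Omega/K)$ is abelian, since it
is an extension of a procyclic group by a central subgroup. Let $F/\Kur$
be a finite extension contained in $\Omega\Kur$, and let $J$ be its
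Galois group. By local class field theory, the upper ramification
groups of $J$ satisfy $[J^k:J^{k+1}]\le q$ for integers $k\ge0$, and
$J^t=J^k$ for $k-1<t\le k$.

\begin{lemma}
\label{lem:abelian}
Let $k\ge1$ and $m\ge\#J^k$. Then $|\tau a-a|\le|\pi|^{1/m}|a|$ for all
$\tau\in J^k$ and $a\in F$.
\end{lemma}

\begin{proof}
In the lower numbering, $J^k=J_i$ with
$i=\int_0^k[J:J^t]\,dt\ge[J:J^k]$. If $\varpi$ is a uniformizer of $F$,
then $\tau a/a\equiv1\pmod{\varpi^i}$ for all $\tau\in J_i$ and
$a\in F^*$. Finally, $\ord(\varpi^i)=i/\#J\ge1/\#J^k$.
\end{proof}

\subsection{Multiplication by a Power of $p$}
Points that are conjugate under inertia satisfy congruences modulo
small fractional powers of $\pi$. Multiplication by a power of $p$
turns these into congruences modulo $\pi$, and Lemma~\ref{lem:powers}
turns those into congruences modulo $\pi^T$.

\begin{proposition}
\label{prop:ramified}
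Let $m$ be a power of $p$, let $n,T\ge1$, and let $X\subset A(\Kbar)$ be
finite.
\begin{enumerate}
\item[\upshape(a)]
Suppose that $X$ is $I_v$-stable and that $e(x)\ge e_0$ for all
$x\in X$, where $1\le e_0\le m$. Then $V_n$ has rank
$O(T^g\sqrt n\,\#X/e_0)$ modulo $\pi^T$ on $[m]X$.
\item[\upshape(b)]
Let $F/\Kur$ be a finite Galois extension, and let $Z\subset A(\Kbar)$
be a finite set that is stable under the absolute Galois group of $F$.
Suppose that $X$ is a union of sets $\tau Z$, where each $\tau\in I_v$
satisfies $|\tau a-a|\le|\pi|^{1/m}|a|$ for all $a\in F$. Then $V_n$ has
rank $O(T^{g+1}\#Z)$ modulo $\pi^T$ on $[m]X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Divide $A(\Kbar)$ into \emph{cells} according to the value
$y=y(\tilde x)$ and the reduction $\bar x\in B(\bar\FF_p)$ of the image
of $\tilde x$ in $B$. Each cell is $I_v$-stable. Upper bounds for ranks
add over a partition of $X$, so we may assume that $X$ and $Z$ lie in
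one cell. In (a) we may further assume that $X$ is a single orbit.

Over the integers of $\Kur$, choose coordinates
$z=(z_1,\dots,z_{g-1})$ on the formal neighborhood of $\bar x$, and a
fiber coordinate $t$ trivializing the $\GG_m$-torsor $G$ over it. We
view $z$ and $t$ as functions on the cell by evaluating at $\tilde x$.
They commute with $I_v$, and $\ord t=\vartheta y$. Fix $t_0\in\CC_v$ of
valuation $\vartheta y$ and put $w=t/t_0$, so that $|w|=1$. Choose
coordinates $z',t'$ at $m\bar x$ in the same way, evaluate them at
$m\tilde x$, and put $w'=t'/t_0^m$.

Let $f$ lie in the unit ball of $V_n\otimes\CC_v$. Trivialize $\Mcal$
near $m\bar x$, and rescale to get vectors of norm one. By (U3)
and~\eqref{eq:gaussian}, the values of $f$ on $[m]X$ are then given by
\begin{equation}
  \label{eq:expansion}
  f(mx)=\sum_{k\in\ZZ}\phi_k(z')\,w'^{\,k},
\end{equation}
where $\phi_k$ is a power series whose coefficients have valuation at
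least $c_0n(my-y_k)^2$. Modulo $\pi^T$, only $O(\sqrt{nT})$ values of
$k$ contribute, and these do not depend on $f$. Also, on the finite set
$X$, each $\phi_k$ is congruent to a polynomial.

In characteristic $p$, multiplication by $m$ on $G$ factors through the
$m$-power Frobenius. So modulo $\pi$, the coordinates $z'$ and the units
$(t'/t^m)^{\pm1}$ are power series in $z_1^m,\dots,z_{g-1}^m$. Moreover,
the $m$th power map is a ring homomorphism
$\Ocal/\pi^{1/m}\to\Ocal/\pi$. Write $\rho(z;a)$ for the number
$\rho(\,\cdot\,,a)$ attached to the family of values of $z$ on $X$, and
similarly for other lists of functions. We conclude that
\begin{equation}
  \label{eq:frobenius}
  \begin{aligned}
  \rho(z';\pi)&\le\rho(z;\pi^{1/m}),\\
  \rho(z',w',w'^{-1};\pi)&\le\rho(z,w,w^{-1};\pi^{1/m}).
  \end{aligned}
\end{equation}

\smallskip
(a) Let $X$ be the orbit of $x$, let $e=e(x)$, and let $\varpi$ be a
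uniformizer of $\Kur(x)$. The powers of $\varpi$ span the integers of
$\Kur(x)$ over those of $\Kur$. So the vector of values on $X$ of any
monomial in $z$ is an $\Ocal$-linear combination of the vectors
$(\tau\varpi^i)_\tau$. These vanish modulo $\pi^{1/m}$ once $i\ge e/m$.
Hence $\rho(z;\pi^{1/m})\le\lceil e/m\rceil\le2e/e_0$.
By~\eqref{eq:frobenius} and Lemma~\ref{lem:powers},
$\rho(z';\pi^T)\ll T^{g-1}e/e_0$. Multiplying by the number of terms
in~\eqref{eq:expansion} gives (a).

\smallskip
(b) The monomials $z^\alpha w^k$, with $k\in\ZZ$, span a free submodule
of $\Ocal^Z$. By Nakayama's lemma it has a basis consisting of at most
$\#Z$ monomials $z^{\alpha_i}w^{k_i}$. For any $\alpha$ and $k$ there is
thus a unique relation
$$
  z^\alpha t^k=\sum_ia_i\,z^{\alpha_i}t^{k_i}\qquad\text{on $Z$},
$$
and its coefficients satisfy $|a_it_0^{k_i-k}|\le1$. The $a_i$ are
algebraic over $\Kur$, and by uniqueness they lie in $F$. On $\tau Z$
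the same relation holds with $\tau a_i$ in place of $a_i$. Dividing by
$t_0^k$ and using the hypothesis on $\tau$, we get
$$
  z^\alpha w^k\equiv\sum_ia_it_0^{k_i-k}z^{\alpha_i}w^{k_i}
  \pmod{\pi^{1/m}}\qquad\text{on all of $X$}.
$$
So $\rho(z,w,w^{-1};\pi^{1/m})\le\#Z$. By~\eqref{eq:frobenius} and
Lemma~\ref{lem:powers}, $\rho(z',w',w'^{-1};\pi^T)\ll T^{g+1}\#Z$, and
(b) follows from~\eqref{eq:expansion}.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}

We first treat reduced points.

\begin{proposition}
\label{prop:reduced}
Let $P$ be a reduced point, let $D=[\Omega(P):\Omega]$, and let $\e>0$.
There is a number $E$ with $1\le E\ll D^{1/(2g)+\e}$ such that
$$
  \hhat(P)\gg D^{-\e}\min\bigl\{D^{-2/g},(EM)^{-3}\bigr\}.
$$
Here $M$ is the number of integers at most $E$ that occur as the order
of $\trop(\s P)$ for some $\s\in\Gamma$, or $M=1$ if there are none.
\end{proposition}

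\begin{proof}
Let $\Lambda_0$ be a large constant, let $\kappa$ be as in
Theorem~\ref{thm:position}, and put
\begin{gather*}
  \Lambda=\lceil\Lambda_0+\log D\rceil,\qquad T=\Lambda^2,\qquad
  \lambda=\Lambda^{\kappa+2g+3},\\
  E=D^{1/(2g)}\lambda^4,\qquad Q=EM\le E^2.
\end{gather*}
We assume that
\begin{equation}
  \label{eq:assumption}
  \hhat(P)\le\lambda^{-18g-9}\min\{D^{-2/g},Q^{-3}\}
\end{equation}
and derive a contradiction when $\Lambda_0$ is large. This is enough,
since any fixed power of $\lambda$ is $O(D^\e)$.

Every integer $n$ chosen below satisfies
$\lambda^{1/g}\ll n\ll D\lambda^9$. Hence $n\ge n_0$,
$\log n\le2\Lambda$ and $(\log n)^\kappa<\lambda$. Write $N=\dim V_n$.
Theorem~\ref{thm:position} and Proposition~\ref{prop:determinant} give
the following principle.

\begin{enumerate}
\item[$(*)$]
\emph{A set of at least $n^g\lambda$ points of height at most
$1/(n\lambda)$ contains points $x_1,\dots,x_N$ with
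$\int_\Gamma\delta_{v,n}(\s\bfx)\,d\s\ll N\Lambda$.}
\end{enumerate}

Let $\mu$ be the distribution of $\trop(\s P)$ for $\s\in\Gamma$. Let
$Z$ be the set of $D$ conjugates of $P$ over $\Omega$. The group $I_v$
permutes the sets $\s Z$ through its central image in $\Gal(\Omega/K)$,
so they all have the same stabilizer in $I_v$. Let $F\subset\Omega\Kur$
be the fixed field of this stabilizer, let $J=\Gal(F/\Kur)$, and put
$$
  Z_k=\bigcup_{\tau\in J^k}\tau Z\qquad(k\ge0).
$$
Then $\#Z_k=D\cdot\#J^k$. By centrality,
$\s Z_k=\bigcup_{\tau\in J^k}\tau\s Z$ for all $\s\in\Gamma$. In
particular, every $\s Z_0$ is $I_v$-stable.

\medskip
\emph{Case 1: the points of order at most $E$ have $\mu$-measure at
least $1/2$.}
At most $Q$ of these points lie in the support of $\mu$. Apply
Lemma~\ref{lem:fejer} with $L=\lceil Q\lambda^{9g+3}\rceil$, and let $X$
be the union of the sets $[a]Z$ over the integers $a$ that it provides.
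These sets have $D$ elements each, because $P$ is reduced. They are
disjoint, because their heights differ. So $\#X\ge D\lambda^{9g+2}$.

Take $n=\lceil Q\lambda\rceil\le2D^{1/g}\lambda^9$. Then
$\#X\ge n^g\lambda$. The points of $X$ have height at most
$L^2\hhat(P)$, and $L^2n\lambda\ll Q^3\lambda^{18g+8}$. So $(*)$
applies, by~\eqref{eq:assumption}. If $x_j\in[a_j]Z$, then the mean of
$\chi(\trop\s x_j)$ is $\hat\mu(a_j)$. Proposition~\ref{prop:bias} and
the Cauchy--Schwarz inequality give
$$
  \int_\Gamma\delta_{v,n}(\s\bfx)\,d\s
  \gg\frac nN\biggl|\sum_{j=1}^N\hat\mu(a_j)\biggr|^2
  \gg\frac{nN}Q\ge N\lambda.
$$
This contradicts $(*)$.

\medskip
\emph{Case 2: $\#J^1\ge\lambda^3$.}
Choose $k\ge1$ with $\lambda^3\le\#J^k<q\lambda^3$, and a power $m$ of
$p$ with $q\lambda^3\le m<pq\lambda^3$. Take
$n=\lfloor(D\lambda^2)^{1/g}\rfloor$, so that $N\gg D\lambda^2$. The set
$[m]Z_k$ has at least $D\lambda^3\ge n^g\lambda$ points, and
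$m^2n\lambda\ll D^{1/g}\lambda^8$. So $(*)$ applies to $[m]Z_k$.

By Lemma~\ref{lem:abelian} and Proposition~\ref{prop:ramified}(b), for
every $\s$ the space $V_n$ has rank $O(T^{g+1}D)$ modulo $\pi^T$ on
$[m]\s Z_k$. This rank is at most $N/2$. Lemma~\ref{lem:rank} now gives
$\delta_{v,n}(\s\bfx)\gg NT$ for every $\s$, which contradicts $(*)$.

\medskip
\emph{Case 3: neither of the above.}
Put $D_0=\#Z_0$ and $e_0=E/\vartheta$. Since we are not in Case~1,
\eqref{eq:order} shows that $e(\s P)\ge e_0$ for a set of $\s$ of
measure at least $1/2$. In particular $D_0\ge e_0$. Since we are not in
Case~2, $D_0\le qD\lambda^3$. Choose a power $m$ of $p$ with
$e_0\le m<pe_0$, and take $n=\lfloor(D_0/\lambda)^{1/g}\rfloor$. Then
$$
  n\ll D^{1/g}\lambda,\qquad N\gg D_0/\lambda,\qquad
  m^2n\lambda\ll D^{2/g}\lambda^{10}.
$$
So $(*)$ applies to $[m]Z_0$. Write the resulting points as $x_j=mP_j$
with $P_j\in Z_0$.

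For $\s\in\Gamma$, let $X_\s$ be the set of $x\in\s Z_0$ with
$e(x)\ge e_0$. It is $I_v$-stable. By
Proposition~\ref{prop:ramified}(a), the rank of $V_n$ modulo $\pi^T$ on
$[m]X_\s$ is
$$
  O\bigl(T^g\sqrt n\,D_0/E\bigr)=O(D_0/\lambda^2),
$$
which is at most $N/4$. Let $N_\s$ be the number of $j$ with
$\s P_j\in X_\s$. Each $P_j$ is a conjugate of $P$, so the mean of
$N_\s$ is at least $N/2$. By Lemma~\ref{lem:rank},
$$
  \int_\Gamma\delta_{v,n}(\s\bfx)\,d\s
  \ge T\log|\pi|^{-1}\int_\Gamma\Bigl(N_\s-\frac N4\Bigr)d\s\gg NT.
$$
This contradicts $(*)$ once more.
\end{proof}

Since $K^\ab\subset\Omega$, the following statement contains
Theorem~\ref{thm:main}.

\begin{theorem}
\label{thm:strong}
Let $A/K$ be a geometrically simple abelian variety of dimension
$g\ge2$ with toric rank one at $v$, and let $\Omega$ be the largest
Galois extension of $K$ in which inertia at $v$ is central. Then every
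nontorsion point $P\in A(\Kbar)$ satisfies
$$
  \hhat(P)\gg[\Omega(P):\Omega]^{-\frac4g+\frac1{8g^2}}.
$$
\end{theorem}

\begin{proof}
Let $D=[\Omega(P):\Omega]$. In this proof $\e$ denotes an arbitrarily
small positive number, which may change from line to line. Take $P_0$,
$b$, $\xi$ and $k_1$ from Lemma~\ref{lem:reduced}, and put
$\theta=[\Omega(P_0,\xi):\Omega(\xi)]$.
Proposition~\ref{prop:torsion} gives $\theta k_1^{2g}\ll Db\le D^2$, so
\begin{equation}
  \label{eq:descent}
  \hhat(P)\gg D^{-\e}\Bigl(\frac\theta{Db}\Bigr)^{1/g}\hhat(P_0).
\end{equation}
We apply Proposition~\ref{prop:reduced} to $P_0$, which has degree
$D/b$ over $\Omega$.

Suppose first that $\theta\ge D^{1/(7g)}$. The trivial bound $M\le E$
gives $\hhat(P_0)\gg D^{-\e}(D/b)^{-3/g}$. Then~\eqref{eq:descent}
yields
$$
  \hhat(P)\gg D^{-\frac4g+\frac1{7g^2}-\e},
$$
which is enough.

Now suppose that $\theta<D^{1/(7g)}$. We show that $M$ is small. Let
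$\Omega'=\Omega(A[k_1])$. The image of $I_v$ in $\Gal(\Omega/K)$ has
order dividing $(q-1)p^\infty$. On the $p$-part of $A[k_1]$, inertia
acts through $\GL_{2g}(\ZZ_p)$, which has an open pro-$p$ subgroup. On
the prime-to-$p$ part it acts through a cyclic group of transvections,
of order dividing $k_1$. So the image of $I_v$ in $\Gal(\Omega'/K)$ has
order dividing $ck_1p^\infty$, for a constant $c$.

Each conjugate $\s P_0$ has degree at most $\theta$ over $\Omega'$.
Therefore $e(\s P_0)$ is the product of an integer at most $\theta$, a
divisor of $ck_1$, and a power of $p$. By~\eqref{eq:order}, the order of
$\trop(\s P_0)$ has the same form, with $c\vartheta$ in place of $c$.
The divisor bound now gives $M\ll\theta D^\e$, so that
$M^3\ll D^{1/(2g)}$. Hence
$$
  \hhat(P_0)\gg D^{-\e}(D/b)^{-3/(2g)}D^{-1/(2g)},
$$
and~\eqref{eq:descent} yields $\hhat(P)\gg D^{-3/g-\e}$. This is again
enough.
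\end{proof}

\section{Consequences and Examples}
\label{sec:complements}

David and Hindry~\cite{DavidHindry} measure a point by an obstruction
index rather than by its degree. Let $\omega(P)$ be the least $n$ such
that a nonzero section of $\Lcal^n$ defined over $\Omega$ vanishes at
$P$. Linear algebra gives $\omega(P)\ll[\Omega(P):\Omega]^{1/g}$. In
these terms our exponent does not depend on the dimension.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:strong}, every nontorsion
point satisfies $\hhat(P)\gg\omega(P)^{-4}$.
\end{corollary}

\begin{proof}
The reductions of Section~\ref{sec:prelim} increase $\omega(P)$ by at
most a bounded factor. Put $n=\max\{\omega(P),n_0\}$. If
$\hhat(P)>n^{-1}(\log n)^{-\kappa}$, we are done. Otherwise
Theorem~\ref{thm:position}, applied to the conjugates of $P$ over
$\Omega$, gives $[\Omega(P):\Omega]\le n^g(\log n)^\kappa$. The term
$1/(8g^2)$ in Theorem~\ref{thm:strong} absorbs the logarithm.
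\end{proof}

\begin{corollary}
Inequality~\eqref{eq:relative} holds on every abelian variety all of
whose geometrically simple factors have dimension at least four and
have toric rank one at some place.
\end{corollary}

\begin{proof}
Enlarge $K$ so that there is an isogeny over $K$ to the product of the
simple factors. A nontorsion point has nontorsion image in one of them,
and we apply Theorem~\ref{thm:main} to that image.
\end{proof}

\begin{example}
Let $f\in\ZZ[x]$ be monic of degree $n\ge5$, with Galois group $S_n$.
The Jacobian of $y^2=f(x)$ is geometrically simple, by a theorem of
Zarhin~\cite{Zarhin}. It has toric rank one at any odd prime modulo
which $f$ has one double root and no other multiple root. Almost all
$f$ of a given degree satisfy both conditions; see Kowalski's appendix
to~\cite{Hall}.

For $f=x^n-x-1$ the Galois group is $S_n$~\cite{Osada}. Let $p$ divide
the discriminant. A multiple root of $f$ modulo $p$ is a root of
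$xf'-nf=(n-1)x+n$. This forces $p\nmid n(n-1)$, so $p$ is odd, the
multiple root is unique, and $f''$ does not vanish at it.
Theorem~\ref{thm:main} therefore applies, and it
gives~\eqref{eq:relative} for all $n\ge9$.
\end{example}

\begin{remark}
Toric rank one is what makes Cases 1 and 3 meet, at ramification about
$D^{1/(2g)}$. In toric rank $t$, the factor $\sqrt n$ in
Proposition~\ref{prop:ramified}(a) would become $n^{t/2}$. Our argument
does not cover the resulting range between $D^{1/(2g)}$ and
$D^{t/(2g)}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AmorosoDvornicich}
F. Amoroso, R. Dvornicich, A lower bound for the height in abelian
extensions, \emph{J. Number Theory} \textbf{80} (2000), 260--272.

\bibitem{AmorosoViada1}
F. Amoroso, E. Viada, Small points on subvarieties of a torus,
\emph{Duke Math. J.} \textbf{150} (2009), 407--442.

\bibitem{AmorosoViada2}
F. Amoroso, E. Viada, Small points on rational subvarieties of tori,
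\emph{Comment. Math. Helv.} \textbf{87} (2012), 355--383.

\bibitem{AmorosoZannier}
F. Amoroso, U. Zannier, A relative Dobrowolski lower bound over abelian
extensions, \emph{Ann. Scuola Norm. Sup. Pisa} \textbf{29} (2000),
711--727.

\bibitem{Baker}
M. Baker, Lower bounds for the canonical height on elliptic curves over
abelian extensions, \emph{Int. Math. Res. Not.} (2003), 1571--1589.

\bibitem{BakerGreen}
M. Baker, A lower bound for average values of dynamical Green's
functions, \emph{Math. Res. Lett.} \textbf{13} (2006), 245--257.

\bibitem{BakerSilverman}
M. Baker, J.H. Silverman, A lower bound for the canonical height on
abelian varieties over abelian extensions, \emph{Math. Res. Lett.}
\textbf{11} (2004), 377--396.

\bibitem{BoschLutkebohmert}
S. Bosch, W. L\"utkebohmert, Degenerating abelian varieties,
\emph{Topology} \textbf{30} (1991), 653--698.

\bibitem{CadoretMoonen}
A. Cadoret, B. Moonen, Integral and adelic aspects of the Mumford--Tate
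conjecture, \emph{J. Inst. Math. Jussieu} \textbf{19} (2020), 869--890.

\bibitem{Carrizosa}
M. Carrizosa, Petits points et multiplication complexe,
\emph{Int. Math. Res. Not.} (2009), 3016--3097.

\bibitem{Chardin}
M. Chardin, Une majoration de la fonction de Hilbert et ses
cons\'equences pour l'interpolation alg\'ebrique,
\emph{Bull. Soc. Math. France} \textbf{117} (1989), 305--318.

\bibitem{ChardinPhilippon}
M. Chardin, P. Philippon, R\'egularit\'e et interpolation,
\emph{J. Algebraic Geom.} \textbf{8} (1999), 471--481; erratum,
\textbf{11} (2002), 599--600.

\bibitem{DavidHindry}
S. David, M. Hindry, Minoration de la hauteur de N\'eron--Tate sur les
vari\'et\'es ab\'eliennes de type C.M., \emph{J. Reine Angew. Math.}
\textbf{529} (2000), 1--74.

\bibitem{Dobrowolski}
E. Dobrowolski, On a question of Lehmer and the number of irreducible
factors of a polynomial, \emph{Acta Arith.} \textbf{34} (1979),
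391--401.

\bibitem{FerragutiPagano}
A. Ferraguti, C. Pagano, $K^\ab$ has the Bogomolov property for
canonical heights, arXiv:2609.24938.

\bibitem{FRSS}
T. Foster, J. Rabinoff, F. Shokrieh, A. Soto, Non-Archimedean and
tropical theta functions, \emph{Math. Ann.} \textbf{372} (2018),
891--914.

\bibitem{Galateau}
A. Galateau, Le probl\`eme de Bogomolov effectif sur les vari\'et\'es
ab\'eliennes, \emph{Algebra Number Theory} \textbf{4} (2010), 547--598.

\bibitem{GaudronRemond}
\'E. Gaudron, G. R\'emond, Nombre de petits points sur une vari\'et\'e
ab\'elienne, \emph{J. Inst. Math. Jussieu} \textbf{24} (2025).

\bibitem{Gubler}
W. Gubler, Non-archimedean canonical measures on abelian varieties,
\emph{Compos. Math.} \textbf{146} (2010), 683--730.

\bibitem{Habegger}
P. Habegger, Small height and infinite nonabelian extensions,
\emph{Duke Math. J.} \textbf{162} (2013), 2027--2076.

\bibitem{Hall}
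C. Hall, An open-image theorem for a general class of abelian
varieties, with an appendix by E. Kowalski,
\emph{Bull. Lond. Math. Soc.} \textbf{43} (2011), 703--711.

\bibitem{HindrySilverman}
M. Hindry, J.H. Silverman, On Lehmer's conjecture for elliptic curves,
in \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989},
Birkh\"auser, 1990, 103--116.

\bibitem{LarsenPink}
M. Larsen, R. Pink, Abelian varieties, $\ell$-adic representations, and
$\ell$-independence, \emph{Math. Ann.} \textbf{302} (1995), 561--579.

\bibitem{Laurent}
M. Laurent, Minoration de la hauteur de N\'eron--Tate, in
\emph{S\'eminaire de Th\'eorie des Nombres, Paris 1981--1982},
Birkh\"auser, 1983, 137--152.

\bibitem{Lech}
C. Lech, Note on multiplicities of ideals, \emph{Ark. Mat.} \textbf{4}
(1960), 63--86.

\bibitem{Lehmer}
D.H. Lehmer, Factorization of certain cyclotomic functions,
\emph{Ann. of Math.} \textbf{34} (1933), 461--479.

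\bibitem{Looper}
N. Looper, Arakelov--Green's functions for dynamical systems on
projective varieties, preprint, 2024.

\bibitem{Mello}
J. Mello, An elliptic Lehmer bound of exponent one at a supersingular
prime, arXiv:2611.32749.

\bibitem{Osada}
H. Osada, The Galois groups of the polynomials $X^n+aX^l+b$,
\emph{J. Number Theory} \textbf{25} (1987), 230--238.

\bibitem{Ratazzi}
N. Ratazzi, Th\'eor\`eme de Dobrowolski--Laurent pour les extensions
ab\'eliennes sur une courbe elliptique \`a multiplication complexe,
\emph{Int. Math. Res. Not.} (2004), 3121--3152.

\bibitem{Serre}
J.-P. Serre, \emph{{\OE}uvres}, Volume IV, nos.~136--138, Springer,
2000.

\bibitem{Silverman}
J.H. Silverman, A lower bound for the canonical height on elliptic
curves over abelian extensions, \emph{J. Number Theory} \textbf{104}
(2004), 353--372.

\bibitem{Zarhin}
Yu.G. Zarhin, Hyperelliptic Jacobians without complex multiplication,
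\emph{Math. Res. Lett.} \textbf{7} (2000), 123--132.

\end{thebibliography}
\end{document}
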